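\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\II}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Boltzmann equation between driven walls]{Uniform bounds for large solutions to the hard-sphere Boltzmann equation between moving non-isothermal walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard-sphere Boltzmann equation in a slab with two diffusely reflecting walls. Each wall has its own temperature and tangential velocity, and both may depend on time. We prove that every nonnegative datum in a polynomially weighted $L^\infty$ space generates a unique global solution, that this solution is bounded uniformly in time, and that all solutions of a given mass eventually enter one fixed ball. No smallness is required of the datum, the mass, the temperature difference or the wall velocities. Since the entropy is not monotone for this problem, the main step is to bound the energy and the entropy independently of time and of the amplitude of the solution.
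\end{abstract}
\maketitle
\thispagestyle{empty}

\tableofcontents

\section{Introduction}
We consider a gas of hard spheres between two parallel walls. Its distribution function $f(t,x,v)\geq0$, with $t\geq0$, $x\in[0,1]$ and $v=(v_1,v_\perp)\in\R^3$, solves
\begin{equation}\label{BE}
\pa_tf+v_1\pa_xf=Q_+(f,f)-\nu[f]f,\qquad f(0,x,v)=f_0(x,v),
\end{equation}
where
\[
Q_+(f,h)(v)=\int_{\R^3}\int_{\S^2}|v-u|f(v')h(u')\,d\sigma du,\qquad
\nu[f](v)=\int_{\R^3}|v-u|f(u)\,du .
\]
Here $d\sigma$ is the uniform probability measure on $\S^2$, and
\[
v'=\frac{v+u}{2}+\frac{|v-u|}{2}\sigma,\qquad u'=\frac{v+u}{2}-\frac{|v-u|}{2}\sigma .
\]
We denote the right-hand side of \eqref{BE} by $Q$. Let $n_0=-1$ and $n_1=1$. At the wall $x=i\in\{0,1\}$ we impose diffuse reflection:
\begin{equation}\label{BC}
f(t,i,v)=j_i(t)\mu_i(t,v)\quad\text{for }n_iv_1<0,\qquad
j_i(t)=\int_{n_iv_1>0}|v_1|f(t,i,v)\,dv,
\end{equation}
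with
\[
\mu_i(t,v)=\frac{1}{2\pi\theta_i(t)^2}\exp\Big(-\frac{v_1^2+|v_\perp-U_i(t)|^2}{2\theta_i(t)}\Big).
\]
The temperatures $\theta_i$ and the tangential velocities $U_i$ are Borel functions of time. We only assume that, for some $\Theta\geq1$,
\begin{equation}\label{wall}
\Theta^{-1}\leq\theta_i(t)\leq\Theta,\qquad |U_i(t)|\leq\Theta .
\end{equation}
This covers plane heat transfer, plane Couette flow and oscillating walls. The mass $M=\iint f\,dvdx>0$ is conserved, and it plays the role of the inverse Knudsen number. The energy and the entropy,
\[
E(t)=\iint|v|^2f\,dvdx,\qquad H(t)=\iint f\log f\,dvdx,
\]
are exchanged with the walls. If the walls are at rest and have the same constant temperature, a combination of $E$ and $H$ decreases. Otherwise the walls supply free energy for all time. It is then a basic question whether the gas can heat up without bound, or concentrate, as $t\to\infty$.

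The renormalized solutions of DiPerna-Lions \cite{DL} were extended to bounded domains by Hamdache \cite{Ham}. Non-isothermal walls were treated by Arkeryd-Cercignani \cite{AC} and Arkeryd-Maslova \cite{AM}; see also Mischler \cite{Mis}. For such walls the a priori estimates depend on the length of the time interval. Arkeryd-Nouri \cite{AN97} obtained the long-time behavior of large solutions for a constant wall temperature, and considered a varying temperature for the collisionless gas. They also constructed large stationary solutions in a slab \cite{AN00}. Time-independent bounds for driven gases are available in perturbative regimes, by methods going back to Guo \cite{Guo}; see \cite{EGKM,DHWZ,DLY,Med}. In the large amplitude theory \cite{DHWY,DW,DHWZ} the $L^\infty$ norm of the datum is arbitrary, but an integral distance to a reference state has to be small. The non-perturbative theories of Desvillettes-Villani \cite{DV} and He-Jiang-Kim-Lee-Park \cite{HJKLP} take uniform bounds as a hypothesis. For the Navier-Stokes-Fourier system with inhomogeneous boundary data, bounded absorbing sets were obtained by Feireisl-Kwon \cite{FK} and Feireisl-\'Swierczewska-Gwiazda \cite{FS}. To our knowledge, no such result was known for the Boltzmann equation.

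In one space dimension one has the interaction functional of Bony \cite{Bony}, which Cercignani \cite{Cer} adapted to the Boltzmann equation. For truncated kernels it gives weak solutions in a slab with diffuse walls \cite{CI}, and strong solutions in the absence of boundaries \cite{BCP,Wyn}. The closest work to ours is the recent paper of Zhu \cite{Zhu}. It proves global well-posedness for hard spheres on the line and on the torus, with a weighted $L^\infty$ bound that grows exponentially in time. That proof starts from the monotonicity of the relative entropy, which is not available here.

We write $\br v=(1+|v|^2)^{1/2}$ and $\|f\|_q=\sup\br v^q|f|$, where the supremum is taken over all $(x,v)$. Throughout the paper $p>7$ is fixed. A \emph{mild solution} is a Borel function $f\geq0$ such that $\|f(t)\|_p$ is locally bounded in $t$, $f(0)=f_0$, \eqref{BC} holds for $t>0$, and
\begin{equation}\label{mild}
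f(t,x,v)=e^{-\int_s^t\nu}f(s,X(s),v)+\int_s^te^{-\int_\tau^t\nu}\,Q_+(f,f)(\tau,X(\tau),v)\,d\tau
\end{equation}
whenever $X(\tau)=x-(t-\tau)v_1$ stays in $[0,1]$ for $s\leq\tau\leq t$. Here $\nu=\nu[f]$ is integrated along the same characteristic. Our results are the following.

\begin{theorem}[Energy and entropy]\label{thmEH}
Assume \eqref{wall}. Let $f$ be a mild solution on $[0,T^*)$, $T^*\leq\infty$, with mass $M$ and $E(0)+|H(0)|\leq B_0$. There are constants $B_1$ and $t_*$ depending only on $M,\Theta,B_0$, and a constant $B_*$ depending only on $M,\Theta$, such that
\[
E(t)+|H(t)|\leq B_1\quad\text{for }0\leq t<T^*,\qquad E(t)+|H(t)|\leq B_*\quad\text{for }t_*\leq t<T^*.
\]
\end{theorem}

\begin{theorem}[Global existence and absorbing ball]\label{thmG}
Assume \eqref{wall} and let $p>7$. For every Borel function $f_0\geq0$ with mass $M>0$ and $\|f_0\|_p\leq Y_0<\infty$, the problem \eqref{BE}, \eqref{BC} has a unique global mild solution, and
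\begin{equation}\label{GE1}
\sup_{t\geq0}\|f(t)\|_p\leq C(M,\Theta,p,Y_0).
\end{equation}
Moreover, there are a radius $Y_*=Y_*(M,\Theta,p)$, independent of the datum, and a time $t^*=t^*(M,\Theta,p,Y_0)$ such that
\begin{equation}\label{GE2}
\|f(t)\|_p\leq Y_*\qquad\text{for all }t\geq t^*.
\end{equation}
\end{theorem}

In particular, the local densities of mass, energy and entropy are bounded for all time. The proof uses both the planar symmetry and the hard-sphere kernel. We do not claim that the constants are uniform as $M\to\infty$, or that solutions converge to a steady state.

We now describe the proof. The walls supply energy and entropy at a rate controlled by the flux $J=j_0+j_1$, so we measure time by $\int J\,dt$. For the energy, we observe that a convex monotone moment in $v_1$, weighted by an exponential of the mass coordinate, is increased by transport and collisions taken together. This bounds the collision integral with weight $|v-u|^3$, for any mass. A second functional expresses that the particles emitted by the walls have to cross the energetic ones. It shows that the flux is too small to raise a large energy.

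For the entropy, we show that a large entropy forces a large dissipation. A beam of bounded amplitude that crosses the slab meets all of the entropy, and collisions between particles with very different values of $f$ are irreversible. The difficulty is to find such a beam, because the walls may emit in short bursts and the gas may be very cold. We obtain it from the following fact: after a collision, the next collision of a particle is unlikely to have a much smaller relative speed.

For the pointwise bound we use the gain term estimates of \cite{Zhu}. As in \cite{DHWY}, the entropy makes the large part of the solution small in an integral sense. We show that this part has a small flux across \emph{every} characteristic, and that the walls damp every characteristic. Hence a large $L^\infty$ norm contracts.

Section 2 collects the estimates on the collision operator and the balance laws. Section 3 gives local solutions. Theorems \ref{thmEH} and \ref{thmG} are proved in Sections 4 and 5. The constants $C,c>0$ may depend on $M$ and $\Theta$, and in the pointwise estimates on $p$. Any further dependence is stated where it occurs.

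\section{Preliminaries}
We write $\CT=\pa_t+v_1\pa_x$, $g=|v-u|$, $g_1=v_1-u_1$, $f_*=f(u)$, $f'=f(v')$, $f_*'=f(u')$, and
\[
\II{\Phi}=\int_0^1\int_{\R^3}\int_{\R^3}\int_{\S^2}\Phi\,d\sigma du\,dv\,dx,\qquad
\mathsf d=(ff_*-f'f_*')\log\frac{ff_*}{f'f'_*}.
\]
The three collision integrals that we use are
\[
N(t)=\II{gff_*},\qquad K(t)=\II{g^3ff_*},\qquad D(t)=\tfrac14\II{g\,\mathsf d}.
\]

\subsection{The gain term}
Put $\nu_1[f](v)=\int|v_1-u_1|f(u)\,du$. For fixed $v$ and $\eta\in(0,1/2]$, let $f_<(u)=f(u)\one_{\{\br u<\eta\br v\}}$ and $f_>=f-f_<$. The following estimates are taken from the proof of \cite[Lemma 4.1]{Zhu}. We recall the argument.

\begin{lemma}\label{gain}
Let $f,h\geq0$, $q>2$ and $\kappa_q=2(q-2)^{-1}(1-\eta)^{-q/2-2}$. At the velocity $v$,
\begin{align}
Q_+(f_<,h)&\leq\kappa_q\|h\|_q\br v^{-q}\nu[f],\label{g1}\\
Q_+(f,h)&\leq2\big(\|f\|_0\|h\|_0\,\nu[f]\,\nu[h]\big)^{1/2},\label{g2}\\
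Q_+(f,f)&\leq C\|f\|_0\big(\nu[f]\,\nu_1[f]\big)^{1/2}.\label{g3}
\end{align}
\end{lemma}
\begin{proof}
Let $a_f(\omega)=\int_0^\infty sf(v+s\omega)\,ds$ and $b_f(\omega)=\int_0^\infty s^3f(v+s\omega)\,ds$. Carleman's representation is
\[
Q_+(f,h)(v)=\frac1\pi\int_{\S^2}\int_{\S^2\cap\omega^\perp}a_f(\omega)a_h(\omega')\,d\omega'd\omega,
\]
with $d\omega$ the surface measure and $d\omega'$ the arc length. The measure $d\omega'd\omega$ is symmetric in $\omega,\omega'$. Also $\nu[f]=\int b_f\,d\omega$ and $\nu_1[f]=\int|\omega_1|b_f\,d\omega$.

If $\br{v+s\omega}<\eta\br v$, then $s\geq(1-\eta)\br v$ and $|v\cdot\omega'|\leq\eta\br v$. Hence $\br{v+r\omega'}^2\geq(1-\eta)(\br v^2+r^2)$, and so $a_h(\omega')\leq\frac12\kappa_q\|h\|_q\br v^{-q}s^2$. This gives \eqref{g1}. Next,
\[
a_f^2=2\int_0^\infty sf(v+s\omega)\int_0^srf(v+r\omega)\,drds\leq\|f\|_0b_f,
\]
so \eqref{g2} follows from the Cauchy-Schwarz inequality. For \eqref{g3} we restrict by symmetry to $|\omega_1'|\leq|\omega_1|$. For fixed $\omega$ this set has length at most $C|\omega_1|$, and we apply the Cauchy-Schwarz inequality again.
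\end{proof}

Since $p>7$, we can and do fix $\eta\in(0,1/2]$ such that $2\kappa_p\leq1-\eta$ and $2\kappa_{p-1}\leq1-\eta$. As $Q_+$ is symmetric,
\begin{equation}\label{split}
Q_+(f,h)\leq Q_+(f_<,h)+Q_+(h_<,f)+Q_+(f_>,h_>).
\end{equation}

\subsection{The entropy dissipation}
From $4(\sqrt a-\sqrt b)^2\leq(a-b)\log(a/b)$ and the Cauchy-Schwarz inequality,
\begin{equation}\label{QND}
\|Q\|_{L^1_{x,v}}\leq\II{g|ff_*-f'f_*'|}\leq2\sqrt{ND}.
\end{equation}
We also use the classical inequalities
\begin{equation}\label{Ark}
ff_*\leq Zf'f_*'+\frac{2\mathsf d}{\log Z},\qquad f'f'_*\leq Zff_*+\frac{2\mathsf d}{\log Z},\qquad Z\geq2 .
\end{equation}
The next lemma bounds the entropy that is met by a bounded part of the gas.

\begin{lemma}\label{cross}
If $0\leq h\leq\min\{f,1\}$, then $\II{g\,h(v)f_*\log_+f_*}\leq C(D+N)$.
\end{lemma}
\begin{proof}
For $0\leq a_0\leq a$ we have $(a-b)\log(a/b)\geq a_0\log(a_0/b)-a_0$. Indeed, the right-hand side is nonpositive if $a_0\leq b$. If $a_0>b$, we use monotonicity in $a$ and $b\log(a_0/b)\leq a_0$. We take $a=ff_*$, $a_0=hf_*$ and $b=f'f'_*$. Since $h\leq1$ and $h\log(h/z)\geq-z$,
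\[
\mathsf d\geq hf_*\log\frac{f_*}{h}+f_*\Big(h\log\frac h{f'}+h\log\frac h{f'_*}\Big)-hf_*
\geq hf_*\log f_*-f_*(f'+f_*'+f).
\]
Let $\vartheta$ be the angle between $\sigma$ and $v-u$. We multiply by $g$ and integrate over $\{f_*\geq1,\ |\cos\vartheta|\leq1/2\}$. There $|v'-u|=g\cos(\vartheta/2)\geq g/2$ and $|u'-u|=g\sin(\vartheta/2)\geq g/2$. Polar coordinates centered at $u$, as in the cancellation lemma of \cite{ADVW}, give
\[
\iint_{|\cos\vartheta|\leq1/2}g\,(f'+f_*')\,d\sigma dv\leq32\,\nu[f](u).
\]
The lemma follows.
\end{proof}

\subsection{Balance laws}
Let $f$ be a mild solution. Since \eqref{mild} holds on every characteristic, balance laws can be integrated over any region of the $(t,x)$ plane bounded by straight lines, with the pointwise values of $f$ as traces. All the integrals below converge because $p>7$. With $\Delta\psi=\int_{\S^2}(\psi(v')+\psi(u'))\,d\sigma-\psi(v)-\psi(u)$, we have
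\begin{equation}\label{weak}
\int Q\psi\,dv=\frac12\iint g\,\Delta\psi\,ff_*\,dudv,\qquad
\int_0^1\Big|\int Q\psi\,dv\Big|dx\leq\|\nabla^2\psi\|_{L^\infty}K .
\end{equation}
Let $J=j_0+j_1$, and let $W=\sum_i\int_{n_iv_1>0}|v_1||v|^2f(t,i,v)\,dv$ be the energy flux onto the walls. Then
\begin{equation}\label{En}
-W\leq E'\leq CJ-W.
\end{equation}

The $H$-theorem holds in the local form
\begin{equation}\label{locH}
\pa_t\int f\log f\,dv+\pa_x\int v_1f\log f\,dv=-\frac14\iiint g\,\mathsf d\,d\sigma dudv .
\end{equation}
Indeed, $f\log f$ is absolutely continuous along characteristics, and $\nu f|\log f|$ and $Q_+\log_+f$ are integrable. So $Q_+\log_-f$ is integrable too, which justifies the usual symmetrization. By \eqref{BC} and $|\log\mu_i|\leq C\br v^2$, the entropy outflow $\Sigma_i=\int n_iv_1f\log f(t,i,v)\,dv$ satisfies
\begin{equation}\label{DG}
|\Sigma_i-G_i|\leq C(W+J),\qquad G_i=\int_{n_iv_1>0}|v_1|f\log\frac{f}{j_i\mu_i}\,dv\geq0 .
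\end{equation}
Here $G_i$ is the Darroz\`es-Guiraud information \cite{DG}. Hence there are constants $b\geq2$ and $C_0$ such that $\CF=H+bE$ obeys
\begin{equation}\label{free}
\CF'+D+G_0+G_1+W\leq C_0J .
\end{equation}
The elementary bound
\begin{equation}\label{logm}
f\log_-f\leq|v|f+e^{-|v|/2}
\end{equation}
gives $H\geq-E-C$. So an upper bound on $\CF$ controls $E$, $|H|$ and $\iint f|\log f|$. It makes the functions $\br vf(t)$ uniformly integrable and tight.

Finally we record an interaction inequality of Bony type, with the sign weight and the localization used in \cite[Lemma 2.2]{Zhu}.

\begin{lemma}\label{Bony}
Let $0\leq a\leq f$ and $|\CT a|\leq|Q|$ on $[s,t]$, and let $0<\ell\leq\infty$. Let $M_a$ bound the mass of $a$, and let $M_\ell$ bound the mass of $f$ in intervals of length $2\ell$, at all times in $[s,t]$. Then
\[
2\int_s^t\II{|g_1|af_*}\leq2MM_a+(M_a+M_\ell)\int_s^t\big(\|Q\|_{L^1_{x,v}}+2J\big)
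+\frac1\ell\int_s^t\|\br va\|_{L^1_{x,v}}\|\br vf\|_{L^1_{x,v}} .
\]
\end{lemma}
\begin{proof}
Let $\phi(z)=\sgn(z)(1-|z|/\ell)_+$, so that $\phi'=2\delta_0-\ell^{-1}\one_{\{|z|<\ell\}}$. We differentiate in time
\[
\int\phi(y-x)\sgn(g_1)\,a(t,x,v)f(t,y,u)\,dxdydvdu,
\]
which is bounded by $MM_a$. Transport gives the kernel $-|g_1|\phi'(y-x)$, and $|g_1|\leq\br v\br u$. The sources and the walls give the middle term, since $\int|v_1|f(t,i,v)\,dv=2j_i$.
\end{proof}

\section{Local-in-time Existence}
\begin{lemma}\label{local}
If $f_0\geq0$ and $\|f_0\|_p<\infty$, there is a unique mild solution on $[0,c/(1+\|f_0\|_p)]$.
\end{lemma}
\begin{proof}
Let $q\in\{p-1,p\}$. Consider the linear problem $(\CT+\nu)h=S$ with the boundary condition \eqref{BC}, where
\[
0\leq\nu\leq B\br v,\qquad|S|\leq\br v^{-q}(a\nu+a')
\]
for constants $B,a,a'$. Only particles with $|v_1|\geq1/t$ can cross the slab by time $t$. So the fluxes $j_i$ of $h$ satisfy
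\[
\sup_{[0,t]}|j_i|\leq C\|h(0)\|_q+Ct(aB+a')+Ct\sup_{[0,t]}|j_{1-i}| .
\]
For $t\leq c$ they are therefore determined by a contraction, which preserves positivity. Since $\int_s^t\nu e^{-\int_\tau^t\nu}d\tau\leq1$ along a characteristic, we obtain
\begin{equation}\label{lin}
\sup_{[0,t]}\|h\|_q\leq C\|h(0)\|_q+a+Ct(aB+a').
\end{equation}

Set $f^0=0$, and define $f^{n+1}\geq0$ by $(\CT+\nu[f^n])f^{n+1}=Q_+(f^n,f^n)$, with \eqref{BC} and the datum $f_0$. We have $\nu[f_>]\leq C\int\br uf\,du$. So \eqref{g2} gives $Q_+(f_>,h_>)\leq C\|f\|_q\|h\|_q\br v^{-q}$. If $\|f^n\|_p\leq Y$, then by \eqref{split} and \eqref{g1},
\[
Q_+(f^n,f^n)\leq\br v^{-p}\big((1-\eta)Y\nu[f^n]+CY^2\big).
\]
By \eqref{lin}, the bound $\|f^n\|_p\leq Y$ propagates in $n$ if $Y$ is a large multiple of $1+\|f_0\|_p$ and $t\leq c/Y$.

The differences $h^n=f^n-f^{n-1}$ solve
\[
(\CT+\nu[f^n])h^{n+1}=2Q_+(f^n,h^n)-Q_+(h^n,h^n)-\nu[h^n]f^n .
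\]
We apply \eqref{split}. We use \eqref{g1} with $q=p-1$ for $Q_+(f^n_<,|h^n|)$, and with $q=p$ for the other terms of that type. Since $\nu[|h^n|]\leq C\br v\|h^n\|_{p-1}$, the right-hand side is bounded in absolute value by
\[
\br v^{1-p}\|h^n\|_{p-1}\big((1-\eta)\nu[f^n]+CY\big).
\]
So \eqref{lin} gives $\sup\|h^{n+1}\|_{p-1}\leq(1-\eta+CtY)\sup\|h^n\|_{p-1}$, which is a contraction for $t\leq c/Y$. The limit is a mild solution. The same estimate for the difference of two solutions gives uniqueness.
\end{proof}

\section{Uniform-in-time Energy and Entropy Bounds}
In this section $f$ is a mild solution, and no constant depends on $\|f\|_p$. Fix a smooth function $0\leq\chi\leq1$ on $\R^3$, with $\chi=1$ for $|v|\leq1$ and $\chi=0$ for $|v|\geq2$. For $R\geq1$ we use the truncated momentum $\psi_R(v)=v_1\chi(v/R)$. By \eqref{BC} and \eqref{wall},
\begin{equation}\label{psi}
|\psi_R|\leq2R,\qquad|\nabla\psi_R|\leq C,\qquad|\nabla^2\psi_R|\leq\frac CR,\qquad\int v_1\psi_Rf(t,i,v)\,dv\geq cj_i(t).
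\end{equation}

\subsection{Estimates on the collision integrals}
\begin{lemma}\label{KN}
For $s\leq t$,
\begin{equation}\label{KNest}
\int_s^tK\leq C\Big(E(t)+\int_s^tW\Big),\qquad\int_s^tN\leq C\Big(1+\int_s^t(D+J)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi=\psi(v_1)$ be convex and nondecreasing. We claim that
\begin{equation}\label{convex}
g\,\Delta\psi\geq-2|g_1|\,|\psi(v_1)-\psi(u_1)| .
\end{equation}
Put $z=(v_1+u_1)/2$. Both $v_1'$ and $u_1'$ are uniformly distributed on $[z-g/2,z+g/2]$. Jensen's inequality on each half of this interval gives
\[
\Delta\psi\geq\psi(z+g/4)+\psi(z-g/4)-\psi(z+g_1/2)-\psi(z-g_1/2).
\]
If $|g_1|\leq g/2$, this is nonnegative by convexity. If $|g_1|>g/2$, it is at least $2\psi(z)-\psi(v_1)-\psi(u_1)\geq-|\psi(v_1)-\psi(u_1)|$. This proves \eqref{convex}.

Let $m(t,x)=\int_0^x\int f\,dvdy\in[0,M]$. No mass crosses the walls, so $\CT m=\int g_1f_*\,du$. Take $\psi=(v_1)_+^2$. By \eqref{weak}, \eqref{convex} and symmetrization in $v,u$,
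\begin{align*}
\frac d{dt}\iint e^{3m}\psi f\,dvdx+e^{3M}W
&\geq\frac12\II{e^{3m}\big(3g_1(\psi(v_1)-\psi(u_1))+g\Delta\psi\big)ff_*}\\
&\geq\frac12\II{|g_1|\,|\psi(v_1)-\psi(u_1)|ff_*}.
\end{align*}
We add the reflected inequality, which has $(v_1)_-^2$ and $e^{3(M-m)}$. Since $\big|v_1|v_1|-u_1|u_1|\big|\geq g_1^2/2$, we get
\begin{equation}\label{g13}
\int_s^t\II{|g_1|^3ff_*}\leq C\Big(E(t)+\int_s^tW\Big).
\end{equation}
Next, $\Delta(v_1^2)=g^2/6-g_1^2/2$. Hence
\[
\frac K{12}\leq\frac d{dt}\iint v_1^2f\,dvdx+W+\frac14\II{gg_1^2ff_*}.
\]
As $gg_1^2\leq g^3/6+C|g_1|^3$, the first estimate follows from \eqref{g13}.

For the second one we follow \cite[Lemma 3.2]{Zhu}. Since $\int|\sigma_1|\,d\sigma=1/2$, the exchange of pre- and post-collisional velocities and \eqref{QND} give
\[
N/2=\II{|g_1|f'f_*'}\leq\II{|g_1|ff_*}+2\sqrt{ND}.
\]
Lemma \ref{Bony} with $a=f$ and $\ell=\infty$ then yields $\int_s^tN\leq C+C\int_s^t(J+\sqrt{ND})$. Young's inequality finishes the proof.
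\end{proof}

\subsection{The energy}
\begin{lemma}\label{energy}
There is $A_0=A_0(M,\Theta)$ such that $E(t)\leq\max\{A_0,2E(0)\}$ for all $t$. Moreover, $E(t)\leq A_0$ whenever $\int_0^tJ\geq C(1+E(0)^{1/2})$.
\end{lemma}
\begin{proof}
We first show that, for $A\geq A_0$,
\begin{equation}\label{band}
A/4\leq E\leq A\ \text{ on }[s,t]\qquad\Longrightarrow\qquad\int_s^tJ\leq C\sqrt A .
\end{equation}
Put $X=A+\int_s^tJ$. By \eqref{En} and \eqref{KNest}, $\int_s^t(W+K)\leq CX$. Let $R^2=A/(288M)$, which is at least $1$ if $A_0$ is large. Let $\zeta(v)=|v|^2(1-\chi(v/3R))$, so that $|\nabla^2\zeta|\leq C$. Define
\[
a=\int\psi_Rf\,dv,\quad\tilde a=\int v_1\psi_Rf\,dv,\quad z=\int\zeta f\,dv,\quad\tilde z=\int v_1\zeta f\,dv .
\]
Then $\int|a|\,dx\leq2RM$ and $A/8\leq E-36R^2M\leq\int z\,dx\leq A$. The functional $I=\iint_{x<y}a(x)z(y)\,dxdy$ satisfies $|I|\leq2RMA$ and
\[
I'=\tilde a(0)\int z\,dx-\tilde z(1)\int a\,dx-\II{\psi_R(v)\zeta(u)g_1ff_*}+\mathcal R .
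\]
The remainder $\mathcal R$ comes from the collisions, and $|\mathcal R|\leq C(A/R+R)K$ by \eqref{weak}. On the support of $\psi_R(v)\zeta(u)$ we have $|v|\leq2R$ and $|u|\geq3R$, so $\zeta(u)\leq9g^2$. Hence the third term is at most $18RK$ in absolute value. Also $|\tilde z(1)|\leq W+CJ$ and $\tilde a(0)\geq cj_0$. Integrating in time gives
\[
cA\int_s^tj_0\leq C\sqrt A\,X .
\]
By reflection the same holds for $j_1$. So $\int_s^tJ\leq CA^{-1/2}(A+\int_s^tJ)$, and \eqref{band} follows if $A_0$ is large.

By \eqref{En}, on an interval as in \eqref{band} the energy rises by at most $C\sqrt A$. This is less than $A/2$ if $A_0$ is large. Therefore, if $E(s)\leq A/2$ and $A\geq A_0$, then $E\leq A$ at all later times. This is the first assertion. By \eqref{band} again, $E$ falls below $A/4$ before $\int_s^tJ$ exceeds $C\sqrt A$. We apply this with $A=2^nA_0,2^{n-1}A_0,\dots,A_0$, where $n\geq0$ is the least integer with $2^nA_0\geq2E(0)$. Summing the geometric series gives the second assertion.
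\end{proof}

The next lemma compares $\int J$ with the physical time.

\begin{lemma}\label{clock}
If $E\leq\bar E$ on $[s,t]$, then, with $C$ depending also on $\bar E$,
\begin{equation}\label{cl1}
\int_s^tJ\leq C(1+t-s),\qquad\int_s^t(W+K)\leq C\Big(1+\int_s^tJ\Big).
\end{equation}
If in addition $H\leq\bar H$ on $[s,t]$, then, with $C$ depending also on $\bar H$,
\begin{equation}\label{cl2}
t-s\leq C\Big(1+\int_s^tJ\Big).
\end{equation}
\end{lemma}
\begin{proof}
The second bound in \eqref{cl1} follows from \eqref{En} and \eqref{KNest}. For the others we use
\[
\frac d{dt}\iint(2x-1)v_1f\,dvdx=2\iint v_1^2f\,dvdx-\sum_i\int v_1^2f(t,i,v)\,dv .
\]
The last sum lies between $cJ$ and $C(W+J)$, and $\iint v_1^2f\leq\bar E$. If $H\leq\bar H$, uniform integrability and tightness give $\iint v_1^2f\geq c$.
\end{proof}

\subsection{The entropy}
The following lemma is the central step.

\begin{lemma}\label{entropy}
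For each $\bar E$ there are $L\geq1$ and $\Lambda$, depending only on $M,\Theta,\bar E$, with the following property. If $E\leq\bar E$ on $[t_0,t_2]$ and $\int_{t_0}^{t_2}J=2L$, then
\[
\CF(t_2)\leq\max\{\CF(t_0)-1,\Lambda\}.
\]
\end{lemma}
\begin{proof}
We assume $\CF(t_2)>\CF(t_0)-1$ and bound $\CF(t_2)$. In this proof $C$ and $c$ may depend on $\bar E$ but not on $L$, while $C_L$ and $c_L$ may depend on $L$. By \eqref{free}, \eqref{KNest} and \eqref{cl1}, there is a constant $C_1\geq1$ such that
\begin{equation}\label{budget}
\int_{t_0}^{t_2}(J+W+D+G_0+G_1+N+K)\leq C_1L .
\end{equation}
Choose $t_1$ with $\int_{t_0}^{t_1}J=L$. By \eqref{cl1}, $t_2-t_1\geq cL-1$.

\medskip
\noindent{\it Step 1. A decomposition according to the last event.}
We test \eqref{BE} with $(x-\frac12)\psi_R$. By \eqref{weak}, \eqref{psi} and \eqref{budget},
\[
\int_{t_0}^{t_1}\iint v_1\psi_Rf\geq cL-CL/R-CR .
\]
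We fix $R$ large, independently of $L$. For large $L$ the right-hand side is then at least $4c_1L$, for some $c_1>0$.

Let $0<r\leq1/(C_1L)$, to be chosen in Step 2. Write $Q_+=Q_+^{\leq r}+Q_+^{>r}$ and $\nu=\nu^{\leq r}+\nu^{>r}$ according to the relative speed $g$. On $[t_0,t_1]$ we split $f=f_1+f_2$, where $f_1,f_2\geq0$ solve
\[
(\CT+\nu)f_1=Q_+^{>r}(f,f),\qquad(\CT+\nu)f_2=Q_+^{\leq r}(f_2,f)+Q_+^{\leq r}(f_1,f).
\]
The function $f_1$ vanishes at time $t_0$ and has the inflow $j_i\mu_i$. The function $f_2$ starts from $f(t_0)$ and has zero inflow. Put
\[
S=\int_{t_0}^{t_1}\iint\nu^{\leq r}f_1\,dvdxdt .
\]
By the mass balance for $f_2$, its mass, its total outflow and $\int_{t_0}^{t_1}\iint\nu^{>r}f_2$ are all at most $M+S$. We test the equation for $f_2$ with $(x-\frac12)\psi_R$. Since $|\psi_R(v')-\psi_R(v)|\leq Cr$ when $g\leq r$, we obtain
\[
\int_{t_0}^{t_1}\iint v_1\psi_Rf_2\leq CR(M+S)+Cr\int_{t_0}^{t_1}N\leq C(1+S).
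\]
Thus, for $L$ larger than a constant independent of $r$,
\begin{equation}\label{f1big}
S\leq1\qquad\Longrightarrow\qquad\int_{t_0}^{t_1}\iint v_1\psi_Rf_1\geq2c_1L .
\end{equation}

The sources of $f_1$ are the collisions with $g>r$, weighted by $gff_*$, and the emissions at the walls, weighted by $j_i$. They form a measure $\Pi(d\alpha)$ of total mass at most $C_1L$. Each event $\alpha$ has a time $s\in[t_0,t_1]$, a position $y$, and a probability law $P_\alpha$ for the outgoing velocity. This law is uniform on a sphere of radius larger than $r/2$, or else it is $|v_1|\mu_i\one_{\{n_iv_1<0\}}dv$. Let $\tau=\tau(\alpha,v_1)$ be the time at which the path $y+(t-s)v_1$ next reaches a wall. By Duhamel's formula, for $\Phi\geq0$,
\begin{equation}\label{rep}
\int_{t_0}^{t_1}\iint\Phi f_1=\iint\int_s^{\min\{\tau,t_1\}}\Phi\,e^{-\int_s^t\nu}\,dt\,P_\alpha(dv)\Pi(d\alpha),
\end{equation}
where $\Phi$ and $\nu$ are evaluated along the path. We need two properties of $P_\alpha$.
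\begin{itemize}
\item[(a)] The law of $v_1$ has a density bounded by $C/r$.
\item[(b)] Draw $v_1$ from this law. Then draw two velocities $v,\tilde v$ with this first component, independently, from the conditional law. The probability that $|v-\tilde v|\leq d$ is at most $Cd/r$.
\end{itemize}
Both are clear for the emissions. On a sphere of radius $\varrho$, the component $v_1$ is uniform on an interval of length $2\varrho$. The conditional law is uniform on a circle of radius $\varrho(1-\sigma_1^2)^{1/2}$. So (b) follows because $(1-\sigma_1^2)^{-1/2}$ is integrable on $(-1,1)$.

\medskip
\noindent{\it Step 2. One can choose $r\geq c_L$ with $S\leq1$.}
Let $0<\beta\leq1/16$. For a fixed event $\alpha$ put
\[
\varpi(v)=\int_s^{\min\{\tau,t_1\}}\nu^{\leq\beta r}e^{-\int_s^t\nu}\,dt\leq1 .
\]
Suppose that $v_1=\tilde v_1$ and $|v-\tilde v|>r\sqrt\beta$. The two paths coincide in the $(t,x)$ plane. If $|u-v|\leq\beta r$, then $|u-\tilde v|>r\sqrt\beta/2\geq\beta r$. Hence, with $\gamma=1/(2\sqrt\beta)$,
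\[
\nu(\tilde v)\geq\nu^{\leq\beta r}(\tilde v)+\gamma\,\nu^{\leq\beta r}(v),
\]
and the same holds with $v$ and $\tilde v$ exchanged. Let $\xi(t)$ and $\tilde\xi(t)$ be the integrals of $\nu^{\leq\beta r}(v)$ and $\nu^{\leq\beta r}(\tilde v)$ along the path from $s$ to $t$. We write $\varpi(v)\varpi(\tilde v)$ as a double integral in time and split it according to which time is later. This gives
\[
\varpi(v)\varpi(\tilde v)\leq\int\tilde\xi'e^{-\tilde\xi}\,\xi e^{-\gamma\xi}\,dt+\int\xi'e^{-\xi}\,\tilde\xi e^{-\gamma\tilde\xi}\,dt\leq\frac{2}{e\gamma}\leq2\sqrt\beta .
\]
By Jensen's inequality, $(\int\varpi\,dP_\alpha)^2$ is at most the expectation of $\varpi(v)\varpi(\tilde v)$ in the sampling (b). That expectation is at most $C\sqrt\beta$. So \eqref{rep} gives
\[
\int_{t_0}^{t_1}\iint\nu^{\leq\beta r}f_1\leq CL\beta^{1/4}.
\]
We fix $\beta$, depending on $L$ but not on $r$, so that this is at most $1/2$. Among the values $r=\beta^k/(C_1L)$ with $0\leq k\leq2C_1L$, there is by \eqref{budget} one for which
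\[
\int_{t_0}^{t_1}\II{\one_{\{\beta r<g\leq r\}}gff_*}\leq1/2 .
\]
For this $r$ we have $S\leq1$ and $r\geq c_L$.

\medskip
\noindent{\it Step 3. A bounded flux reaches a wall.}
We take $\Phi=v_1\psi_R\leq v_1^2\one_{\{|v|\leq2R\}}$ in \eqref{rep}, and note that $|v_1|(\tau-s)\leq1$. The velocities with $|v_1|\leq\delta$ contribute at most $\delta C_1L$. The times $t\leq s+\delta$ contribute at most $4R^2\delta C_1L$. We fix $\delta\in(0,1)$, independently of $L$, so that the sum is at most $c_1L$. By \eqref{f1big}, the measure
\[
\Gamma=\one_{\{|v|\leq2R,\ |v_1|\geq\delta,\ \tau\geq s+\delta\}}\,e^{-\int_s^{s+\delta}\nu}\,P_\alpha(dv)\Pi(d\alpha)
\]
has mass at least $c_1L/(2R)$. We now fix $L$ so large that the conditions of Step 1 hold, this mass is at least $1$, and $t_2-t_1\geq1+1/\delta$. All the paths in $\Gamma$ then satisfy $\tau\leq s+1/\delta\leq t_2-1$.

On these paths $\nu\leq C\int\br uf\,du$. Property (a) and the change of variables $v_1\mapsto y+(t-s)v_1$ give
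\[
\int\Big(\int_{s+\delta}^\tau\nu\,dt\Big)d\Gamma\leq\int\int_{s+\delta}^{s+1/\delta}\frac{C\|\br vf(t)\|_{L^1_{x,v}}}{r(t-s)}\,dt\,\Pi(d\alpha)\leq C_L .
\]
By Chebyshev's inequality, $\Gamma'=e^{-\int_{s+\delta}^\tau\nu}\,\Gamma$ has mass at least $c_L$. This measure counts particles that reach a wall with no further collision. After a reflection of the slab, we may assume that at least half of its mass arrives at $x=0$. Let $k(t)\,dt$ be the distribution of the arrival time $\tau$ for this part. Then $k\leq j_0$ a.e., by \eqref{mild}. Since $|\pa\tau/\pa v_1|=(\tau-s)/|v_1|\geq\delta/(2R)$, property (a) shows that the density $k$ exists and can be chosen with
\[
k(t)\leq C_L\,\Pi\{\alpha:\ t-1/\delta\leq s\leq t\}.
\]
Consequently, with $\bar k(t)=\sup_{[t-1,t]}k$,
\begin{equation}\label{k}
k\leq C_L,\qquad\int k\,dt\geq c_L,\qquad\int\bar k\,dt\leq C_L .
\end{equation}

\medskip
\noindent{\it Step 4. The reflected beam meets all of the entropy.}
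For $s\in[t_0,t_2-1]$ and $v_1\in[1,2]$, consider the ray $x=v_1(t-s)$, $s\leq t\leq s+1/v_1$, which joins the two walls. Let $\Psi=1+\int\br u^2f\,du$. By \eqref{k},
\[
\int k(s)\int_1^2\Big(\int_{\rm ray}\Psi\,dt\Big)dv_1ds\leq\int_{t_0}^{t_2}\bar k(t)\int_0^1\Psi\,dxdt\leq C_L .
\]
So there is a set $\mathcal G$ of rays, with $\iint_{\mathcal G}k(s)\,dsdv_1\geq c_L$, on which $\int_{\rm ray}\Psi\,dt\leq C_L$. On these rays, \eqref{mild} and \eqref{BC} give $f\geq c_Lj_0(s)$ for all $|v_\perp|\leq1$. Hence, for $c_L$ small enough,
\[
h(t,x,v)=c_L\,k(t-x/v_1)\,\one_{\mathcal G}(t-x/v_1,v_1)\,\one_{\{|v_\perp|\leq1\}}
\]
satisfies $h\leq\min\{f,1\}$ a.e. Lemma \ref{cross} and \eqref{budget} yield
\[
\iint_{\mathcal G}k(s)\Big(\int_{\rm ray}\int|v_1-u_1|f_*\log_+f_*\,dudt\Big)dsdv_1\leq C_L .
\]
So the inner integral is at most $C_L$ on some ray of $\mathcal G$. On the same ray, \eqref{logm} bounds the corresponding integral with $\log_-f_*$ by $C\int_{\rm ray}\Psi\,dt\leq C_L$.

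We integrate \eqref{locH} over the triangle bounded by this ray, the wall $x=1$ and the line $t=s$. By \eqref{DG} and \eqref{budget},
\[
H(s)\leq\int_{\rm ray}\int|v_1-u_1|f_*|\log f_*|\,dudt+\int_{t_0}^{t_2}(|\Sigma_1|+D)\leq C_L .
\]
Finally, \eqref{free} gives $\CF(t_2)\leq\CF(s)+2C_0L\leq C_L$, and we let $\Lambda$ be this constant.
\end{proof}

\subsection{Proof of Theorem \ref{thmEH}}
By Lemma \ref{energy}, $E\leq\bar E=\max\{A_0,2B_0\}$. Divide $[0,T^*)$ into consecutive intervals on which $\int J=2L$, the last one being possibly incomplete. Within each interval $\CF$ rises by at most $2C_0L$. So Lemma \ref{entropy} gives
\[
\CF(t)\leq\max\{\CF(0),\Lambda\}+2C_0L\qquad\text{for }0\leq t<T^*,
\]
which is the first bound.

Now \eqref{cl2} applies, and $\int_0^tJ\geq ct-1$ with $c=c(M,\Theta,B_0)$. By Lemma \ref{energy}, $E\leq A_0$ after a time depending only on $M,\Theta,B_0$. From that time on we use Lemma \ref{entropy} with $\bar E=A_0$, so that $L$ and $\Lambda$ depend only on $M,\Theta$. On each complete interval $\CF$ either drops by $1$ or ends below $\Lambda$. After a number of intervals controlled by $M,\Theta,B_0$, it therefore stays below $\Lambda+2C_0L$. By \eqref{cl2} this happens before a time $t_*(M,\Theta,B_0)$. \qed

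\section{Global-in-time Existence}
Until the last subsection, $f$ is a mild solution with $E+|H|\leq B$ on $[s_0,T^*)$. All time intervals lie in $[s_0,T^*)$, and the constants may depend on $B$. By \eqref{free}, \eqref{KNest} and \eqref{cl1},
\begin{equation}\label{unif}
\int_s^t(J+D+N)\leq C(1+t-s).
\end{equation}

\subsection{Damping along characteristics}
\begin{lemma}\label{damp}
There is $T_0$ such that $\int_s^t\nu\geq1$ along every characteristic that stays in $[0,1]$ during $[s,t]$, provided $t-s\geq T_0$.
\end{lemma}
\begin{proof}
Let $(X(\cdot),v)$ be the characteristic. The flux of $\psi_R$ across it is $\int(u_1-v_1)\psi_R(u)f_*\,du$, which is at most $2R\nu$ in absolute value. We write the balance of $\int\psi_Rf\,dv$ on $(0,X)$ and on $(X,1)$. By \eqref{weak} and \eqref{psi},
\[
c\int_s^tJ\leq4R\int_s^t\nu+CR+\frac CR\int_s^tK .
\]
By \eqref{cl1}, a large fixed $R$ absorbs the last term. So $\int_s^t\nu\geq c\int_s^tJ-C$, and \eqref{cl2} finishes the proof.
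\end{proof}

\subsection{Smallness of the flux of the large part}
For $\la>0$ let $f^\la=(f-\la\br v^{-p})_+$, and let $\one_\la$ be the indicator of $\{f^\la>0\}$. Then $\CT f^\la=\one_\la Q$.

\begin{lemma}\label{small}
Fix $T\geq1$. There is a function $\omega(\la)$, depending only on $M,\Theta,p,B,T$ and tending to $0$ as $\la\to\infty$, such that $\int_s^t\nu_1[f^\la]\leq\omega(\la)$ along every characteristic with $t-s\leq T$.
\end{lemma}
\begin{proof}
All limits in this proof are uniform in the solution and in $[s,t]$. Considering $|v|\leq R$ and $|v|>R$ separately, we get from the entropy and energy bounds
\[
\eps_\la:=\sup_{[s,t]}\iint\br vf\one_\la\,dvdx\to0\qquad\text{as }\la\to\infty .
\]
Uniform integrability also gives $M_\ell\to0$ as $\ell\to0$. By Lemma \ref{Bony} with $a=f^{\la/2}$, \eqref{QND} and \eqref{unif},
\[
\int_s^t\II{|g_1|f^{\la/2}f_*}\leq C\big(M_\ell+\eps_{\la/2}/\ell\big),\qquad0<\ell\leq1 .
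\]
So the left-hand side tends to $0$ as $\la\to\infty$.

The collisions with $|g_1|\leq\eps g$ are rare. Indeed, \eqref{Ark} and the exchange of pre- and post-collisional velocities give
\[
\II{\one_{\{|g_1|\leq\eps g\}}gff_*}\leq Z\eps N+\frac{8D}{\log Z}.
\]
Since $f\one_\la\leq2f^{\la/2}$, it follows that
\[
\int_s^t\iint\one_\la\nu f\leq\frac2\eps\int_s^t\II{|g_1|f^{\la/2}f_*}+CZ\eps+\frac C{\log Z}.
\]
Choosing first $Z$ large and then $\eps$ small, we see that the left-hand side tends to $0$ as $\la\to\infty$. By the second inequality in \eqref{Ark}, so does $\int_s^t\iint\one_\la Q_+$. Hence
\[
q_\la:=\int_s^t\iint\one_\la|Q|\,dvdxdt\to0 .
\]

Testing $\CT f^\la=\one_\la Q$ with $(2x-1)\sgn v_1$ bounds the total flux of $f^\la$ through the walls:
\[
w_\la:=\sum_i\int_s^t\int|v_1|f^\la(\tau,i,v)\,dvd\tau\leq2(1+T)\eps_\la+q_\la .
\]
Finally, let $(X(\cdot),v)$ be the characteristic, and differentiate in time
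\[
\iint\sgn(y-X(\tau))\sgn(u_1-v_1)f^\la(\tau,y,u)\,dudy .
\]
Transport across the line $y=X(\tau)$ contributes $2\nu_1[f^\la]$. Therefore $2\int_s^t\nu_1[f^\la]\leq2\eps_\la+q_\la+w_\la$. If the characteristic lies on a wall, then $v_1=0$ and the integral is directly bounded by $w_\la$.
\end{proof}

\subsection{Contraction of large amplitudes}
\begin{lemma}\label{contr}
There are constants $T,Y_1,C_2$, depending only on $M,\Theta,p,B$, with the following property. Let $Y\geq Y_1$, and suppose that one of these conditions holds:
\begin{itemize}
\item[(i)] $\|f\|_p\leq Y$ on $[s_0,t]$, and $Y\geq C_2\|f(s_0)\|_p$;
\item[(ii)] $t\geq s_0+2T$, and $\|f\|_p\leq Y$ on $[t-2T,t]$.
\end{itemize}
Then $\|f(t)\|_p\leq(1-\eta/2)Y$.
\end{lemma}
\begin{proof}
Let $C_3$ be a bound for $\br v^p\mu_i$. We fix $T\geq\max\{1,T_0\}$ and $0<\delta\leq\eta/10$ such that
\begin{equation}\label{Tdelta}
C_3\int_{|v_1|\leq1/T}|v_1|\br v^{-p}dv\leq\frac18,\qquad
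C_3\int_{\R^3}|v_1|\min\{\delta,2\br v^{-p}\}\,dv\leq\frac18 .
\end{equation}

Let $\la=\eps Y$ with $0<\eps<1$, and write $f=f^\la+(f-f^\la)$. The second part is at most $\eps Y\br u^{-p}$. At any time when $\|f\|_p\leq Y$, \eqref{g2} and \eqref{g3} give
\[
Q_+(f,f)\leq2Q_+(f-f^\la,f)+Q_+(f^\la,f^\la)\leq Y\big(5\sqrt\eps\,\nu+C\eps^{-1/2}\nu_1[f^\la]\big).
\]
The same argument bounds $Q_+(f_>,f_>)$ by this expression times $\eta^{-p}\br v^{-p}$. So \eqref{split} and \eqref{g1} give
\[
\br v^pQ_+(f,f)\leq(1-\eta)Y\nu+\eta^{-p}Y\big(5\sqrt\eps\,\nu+C\eps^{-1/2}\nu_1[f^\la]\big).
\]
Consider a characteristic of duration at most $T$, during which $\|f\|_p\leq Y$. Let $\mathcal I$ be the last integral in \eqref{mild}, and let $\vartheta=e^{-\int\nu}$ be the total damping factor. Note that $\int_s^t\nu e^{-\int_\tau^t\nu}d\tau=1-\vartheta$. We choose $\eps$ small, and then $Y_1$ so large that Lemma \ref{small} makes the terms with $\nu_1[f^\la]$ small for $Y\geq Y_1$. We obtain
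\begin{equation}\label{Iest}
\mathcal I\leq\delta Y,\qquad\br v^p\mathcal I\leq\big((1-\eta)(1-\vartheta)+\delta\big)Y .
\end{equation}

Next we bound $j_i(t')$ for $\max\{s_0,t-T\}\leq t'\leq t$. By \eqref{Tdelta}, the velocities with $|v_1|\leq1/T$ contribute at most $Y/(8C_3)$. We follow the other velocities backward until they meet the opposite wall or the time $s_0$. By \eqref{Iest} and \eqref{Tdelta}, the terms $\mathcal I$ contribute at most $Y/(8C_3)$. For the opposite wall we use the change of variables $s=t'-1/|v_1|$ and the Gaussian decay of $\mu_{1-i}$. Its contribution is at most $C\int_{\max\{s_0,t'-T\}}^{t'}J$, which is bounded by \eqref{unif}. The time $s_0$ contributes at most $C\|f(s_0)\|_p$, and nothing under (ii). Thus, if $Y_1$ and $C_2\geq2$ are large,
\begin{equation}\label{jest}
C_3\,j_i(t')\leq Y/2 .
\end{equation}

Now fix $(x,v)$. We follow the characteristic backward from time $t$ until it first meets an incoming boundary value, the time $s_0$, or the time $t-T$.

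\medskip
\noindent{\it Case 1. It meets the boundary or the time $s_0$.} By \eqref{jest} or (i), the starting value of $\br v^pf$ is at most $Y/2\leq(1-\eta)Y$. So \eqref{mild} and \eqref{Iest} give $\br v^pf(t,x,v)\leq(1-\eta+\delta)Y$.

\medskip
\noindent{\it Case 2. It reaches the time $t-T$.} The starting value is at most $Y$, and $\vartheta\leq1/e$ by Lemma \ref{damp}. So $\br v^pf(t,x,v)\leq(1-\eta(1-1/e)+\delta)Y$.

\medskip
Both bounds are at most $(1-\eta/2)Y$, because $\delta\leq\eta/10$.
\end{proof}

\subsection{Proof of Theorem \ref{thmG}}
Let $[0,T^*)$ be the maximal interval of existence given by Lemma \ref{local}. The quantity $E(0)+|H(0)|$ is bounded in terms of $Y_0$ and $p$. By Theorem \ref{thmEH}, Lemma \ref{contr} applies with $s_0=0$ and $B=B_1$. For $t<T^*$ put $Y=\sup_{[0,t]}\|f\|_p<\infty$. If $Y\geq\max\{Y_1,C_2Y_0\}$, then condition (i) holds at every time in $[0,t]$. This would give $Y\leq(1-\eta/2)Y$, which is impossible. Hence $\|f(t)\|_p\leq\max\{Y_1,C_2Y_0\}$ on $[0,T^*)$. Lemma \ref{local} then shows that $T^*=\infty$, and \eqref{GE1} is proved.

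We now apply Lemma \ref{contr} with $s_0=t_*$ and $B=B_*$. The corresponding constants $T$ and $Y_*:=Y_1$ depend only on $M,\Theta,p$. By (ii), a bound $\|f\|_p\leq Y$ on $[s,\infty)$, with $s\geq t_*$ and $Y\geq Y_*$, improves to $(1-\eta/2)Y$ on $[s+2T,\infty)$. Starting from \eqref{GE1}, we reach \eqref{GE2} after a number of steps that depends only on $M,\Theta,p,Y_0$. \qed

\begin{thebibliography}{99}
\bibitem{AC} L. Arkeryd and C. Cercignani, A global existence theorem for the initial-boundary value problem for the Boltzmann equation when the boundaries are not isothermal. {\it Arch. Ration. Mech. Anal.} {\bf 125} (1993), 271--287.
\end{thebibliography}

\end{document}
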